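\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\title{The least prime that distinguishes two newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that two distinct newforms of weight $k\ge2$ and levels dividing $N$ have different Hecke eigenvalues at some prime $p\le k^C\exp(C\sqrt{\log N\log\log N})$, where $C$ is absolute. For fixed weight this is $N^{o(1)}$, whereas earlier unconditional bounds were powers of $N$. One input is the recent zero-free half-plane for Dedekind zeta-functions.
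\end{abstract}

\section{Introduction}

A newform is usually identified by its first few Fourier coefficients, and one would like to know how many are needed. Throughout, $k\ge2$ and $N\ge3$ are integers, and
\[
f=\sum_{n\ge1}a_nq^n,\qquad g=\sum_{n\ge1}b_nq^n
\]
are distinct normalised newforms of weight $k$ and levels dividing $N$, with arbitrary characters $\chi_f$ and $\chi_g$.\footnote{Forms of different weights are easily told apart, because $a_p^2-a_{p^2}=\chi_f(p)p^{k-1}$ for $p\nmid N$.} Put
\[
\PP=\{p\nmid N: a_p\ne b_p\}.
\]
When $\chi_f=\chi_g$, Sturm's bound \cite{Sturm} gives $a_n\ne b_n$ for some $n\ll kN\log\log N$. This bound ignores the fact that $f$ and $g$ are eigenforms, and computation suggests that it is far from the truth \cite{CG}. The Riemann hypothesis for Rankin--Selberg $L$-functions implies that $\min\PP$ is at most a power of $\log kN$; see Goldfeld and Hoffstein \cite{GH} and \cite[Proposition 5.22]{IK}. Our subject is the estimate
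\begin{equation}\label{goal}
\min\PP\ll_{k,\varepsilon}N^{\varepsilon}\qquad\text{for every }\varepsilon>0.
\end{equation}
This is the analogue for modular forms of Vinogradov's conjecture on the least quadratic non-residue. It contains that conjecture, as one sees by taking $g$ to be a quadratic twist of a fixed $f$.

There have been two lines of attack. The first is through the Rankin--Selberg $L$-function. The convexity bound yields a power of $N$, even on $\GL_n$ \cite{Brumley}. With one form held fixed, Kowalski, Michel and VanderKam \cite[Corollary 1.3]{KMV} used subconvexity to find a differing coefficient of index $n\ll N^{1-1/40+\varepsilon}$. Humphries and Yang \cite{HY} have recently replaced $1/40$ by $1/32$, and Raju \cite{Raju} has a somewhat larger saving at prime levels. Duke and Kowalski \cite{DK} showed with the large sieve that a power of $\log N$ suffices for almost all pairs in suitable families, but this says nothing about a given pair.

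The second line is Serre's \cite[\S8]{Serre}. For elliptic curves, he reduced the Galois representations modulo a small prime and applied the Chebotarev density theorem, assuming the Riemann hypothesis for Dedekind zeta-functions. A zero-free half-plane is enough for such arguments, and one is now available. OpenAI \cite{OpenAI} obtained it for Dirichlet $L$-functions, and Cureton and Thorner \cite{CT} and Liu \cite{Liu} extended it to all number fields. These results do not cover the $L$-functions of general newforms. Moreover, Serre's method loses a power of the degree of the coefficient field, and that degree can be a power of $N$.

We show that a large coefficient field, which defeats the second method, makes the first one succeed.

\begin{thm}\label{thm1}
There is an absolute constant $C$ such that $a_p\ne b_p$ for some prime $p\nmid N$ with
\[
p\le k^C\exp\big(C\sqrt{\log N\log\log N}\big).
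\]
In particular, \eqref{goal} holds.
\end{thm}

As far as we know, all previous unconditional bounds for general pairs are fixed powers of $N$, even when one of the forms is fixed. Our proof quotes the half-plane of the preprints \cite{CT,Liu}, stated as Lemma~\ref{qrh} below. Any fixed half-plane would do equally well.

Ramakrishnan \cite{Ram94} proved that two cusp forms on $\GL_2$ which agree outside a set of primes of density less than $1/8$ are equal. This proportion is reached already in the range of Theorem~\ref{thm1}.

\begin{thm}\label{thm2}
For each $\varepsilon\in(0,1/8)$ there is a constant $C=C(\varepsilon)$ such that
\begin{equation}\label{count}
\#\{p\le x:p\in\PP\}\ge\Big(\frac18-\varepsilon\Big)\frac{x}{\log x}
\end{equation}
whenever $x\ge k^C\exp(C\sqrt{\log N\log\log N})$.
\end{thm}

Theorem~\ref{thm1} follows on taking $\varepsilon=1/16$. We prove \eqref{count} in two ranges. Put
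\[
\LL=\log kN,\qquad F=\Q\big(|a_p|^2,|b_p|^2:p\nmid N\big),\qquad D=[F:\Q].
\]

\begin{lemma}\label{small}
There is a constant $C_1=C_1(\varepsilon)$ such that \eqref{count} holds for $x\ge(Dk\LL)^{C_1}$.
\end{lemma}

\begin{lemma}\label{large}
There is a constant $C_2=C_2(\varepsilon)$ such that \eqref{count} holds if
\[
x\ge\LL^{C_2}\qquad\text{and}\qquad\log D\ge C_2\Big(1+\frac{\LL\log\LL}{\log x}\Big).
\]
\end{lemma}

Let us deduce Theorem~\ref{thm2}. Treating $k\le N$ and $k>N$ separately, we have $\LL\log\LL\ll(\log k)^2+\log N\log\log N$. For $x$ as in the theorem it follows, with absolute implied constants, that
\[
\LL\log\LL\ll C^{-2}(\log x)^2,\qquad 1\ll\log(k\LL)\ll C^{-1}\log x.
\]
Take $C$ large in terms of $C_1$ and $C_2$, so that in particular $x\ge\LL^{C_2}$. If Lemma~\ref{small} does not apply, then $\log D>C_1^{-1}\log x-\log(k\LL)\ge(2C_1)^{-1}\log x$. The lower bound for $\log D$ required by Lemma~\ref{large} is $O(C_2C^{-1}\log x)$, so that lemma applies instead. This proves Theorem~\ref{thm2}.

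For fixed $k$, the two lemmas bound $\min\PP$ by a power of $\log N$ when $D$ is at most a fixed power of $\log N$ or at least a fixed power of $N$. We do not obtain this for the intermediate degrees, nor do we improve on Sturm's bound when $k$ is large compared with $N$.

\begin{cor}
Let $X$ be the bound in Theorem~\ref{thm1}. The coefficient field of $f$ is generated by the $a_p$ with $p\le X$ and $p\nmid N$. The $\Q$-algebra generated by the Hecke operators $T_n$, $(n,N)=1$, on $S_k(\Gamma_1(N))$ is generated by the $T_p$ for the same primes.
\end{cor}

Indeed, the field and the algebra are both finite products of number fields, and their homomorphisms to $\mathbb C$ correspond to distinct newforms of level dividing $N$. By Theorem~\ref{thm1} the stated generators separate these homomorphisms, so they generate a subalgebra of full dimension.

We explain informally in \S\ref{why} why the two ranges meet. The sums over primes are estimated in \S\ref{sums}, and a prime for reducing the forms is found in \S\ref{aux}. Lemma~\ref{small} is proved in \S\ref{pf1} and Lemma~\ref{large} in \S\ref{pf2}.

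\section{Reasons for passing to conjugates}\label{why}

Let $K$ be the number field generated by all the $a_n$ and $b_n$. For $p\nmid N$ we have $\chi_f(p)\in K$ and
\begin{equation}\label{conj}
a_p=\chi_f(p)\overline{a_p},
\end{equation}
and likewise for $g$. Hence $F\subseteq K$. For every embedding $\sigma:K\to\mathbb C$, the conjugates $f^\sigma$ and $g^\sigma$ are newforms of the same weight and levels as $f$ and $g$. They satisfy Deligne's bounds \cite{Deligne}
\begin{equation}\label{deligne}
|a_p^\sigma|,\ |b_p^\sigma|\le2p^{(k-1)/2},\qquad|a_n^\sigma|,\ |b_n^\sigma|\le2n^{k/2}.
\end{equation}

The set $\PP$ is the same for $(f^\sigma,g^\sigma)$ as for $(f,g)$, but the $L$-functions are different. We therefore need a good zero-free region for only one conjugate pair, and if there are many conjugates then a zero density estimate will supply it. Rohrlich \cite{Rohrlich} used Galois conjugation in a similar way, to pass from an average to an individual statement about central values.

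The rest of this section is only a sketch, with $k$ fixed. To control primes of size $x$ we need a zero-free region of width about $\delta=\log\log N/\log x$. At most $N^{O(\delta)}$ of the relevant $L$-functions fail to have one. Thus conjugation succeeds when
\[
\log x\gg\frac{\log N\log\log N}{\log D}.
\]
On the other hand, $F$ has a suitable prime of norm $(D\log N)^{O(1)}$, and Serre's method succeeds when $\log x\gg\log D+\log\log N$. The first condition weakens as $D$ grows and the second strengthens. They cross when $\log D$ is about $\sqrt{\log N\log\log N}$.

Many conjugates of $f$ may be twists of one another, and these have the same adjoint $L$-function. This is why we work with $F$, which is insensitive to twisting, and not with $K$.

\section{The sums over primes}\label{sums}

From now on $\varepsilon$ is fixed, implied constants depend at most on $\varepsilon$, and $x$ is large in terms of $\varepsilon$. The last assumption is harmless in both lemmas because $\LL\ge\log6>1$. We write $d_E$ for the absolute value of the discriminant of a number field $E$.

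\begin{definition}[The weight and the mean]
Fix a smooth function $w:(0,\infty)\to[0,1]$, with compact support in $(0,1)$, whose Mellin transform $W(s)=\int_0^\infty w(u)u^{s-1}\,du$ satisfies $W(1)\ge1-\varepsilon$. For a function $h$ on the primes not dividing $N$, put
\[
\M(h)=\frac1{W(1)x}\sum_{p\nmid N}h(p)w(p/x)\log p.
\]
The mean of a set of primes is the mean of its indicator function.
\end{definition}

Since $w(p/x)\log p\le\log x$, the inequality \eqref{count} follows from
\begin{equation}\label{target}
\M(\PP)\ge\frac18-\frac\varepsilon2.
\end{equation}

We use two results on zeroes.

\begin{lemma}[Cureton and Thorner {\cite[Theorem 1.1, Corollary 1.2]{CT}}]\label{qrh}
Let $\theta=1/32$. The $L$-function of a finite-order Hecke character of any number field has no zeroes with $\Re s>1-\theta$.
\end{lemma}

The main theorem of Liu \cite{Liu} gives the same statement with a value of $\theta$ exceeding $1/8$.

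Below, a \emph{cuspidal representation} means a cuspidal automorphic representation $\Pi$ of $\GL_n(\mathbb A_\Q)$, with $2\le n\le4$ and with central character of finite order. We write $\lambda_\Pi(p)$ for the trace of its Satake matrix at an unramified prime $p$.

\begin{lemma}[Thorner and Zaman {\cite[Theorem 1.2]{TZ}}]\label{density}
Let $Q,T\ge1$ and $0\le\delta\le1$. The number of cuspidal representations $\Pi$ of analytic conductor at most $Q$ for which $L(s,\Pi)$ has a zero in the region
\begin{equation}\label{box}
\Re s>1-\delta,\qquad|\Im s|\le T
\end{equation}
is $O((QT)^{c\delta})$, where $c=4^4\cdot10^7$.
\end{lemma}

\begin{lemma}[The explicit formula]\label{explicit}
Let $L(s)$ and $Q$ be given in one of the following ways.
\begin{enumerate}
\item[(a)] $L(s)$ belongs to a primitive finite-order Hecke character of $E$ of conductor $\mathfrak f$, and $Q=3^{[E:\Q]}d_E\Nm\mathfrak f$.
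\item[(b)] $L(s)$ belongs to a cuspidal representation of analytic conductor at most $Q$, where $Q\ge3$.
\end{enumerate}
Write $-L'/L(s)=\sum_m\Lambda_L(m)m^{-s}$, and let $r\in\{0,1\}$ be the order of the pole at $s=1$. If $0<\delta\le1/2$, $T\ge1$, and $L(s)$ has no zero in \eqref{box}, then
\[
\sum_m\Lambda_L(m)w(m/x)=rW(1)x+O\big((x^{1-\delta}+x/T)\log Q\big).
\]
\end{lemma}

\begin{proof}
Apply \cite[Theorem 5.11]{IK} to the function $w(u/x)$, which is supported in $u>1$. Integration by parts gives $W(s)\ll(1+|\Im s|)^{-3}$ for $0\le\Re s\le1$. The gamma factors enter through an integral on $\Re s=1/2$, which is $O(x^{1/2}\log Q)$. Hence the sum equals
\[
rW(1)x-\sum_\rho W(\rho)x^\rho+O(x^{1/2}\log Q),
\]
where $\rho$ runs over the non-trivial zeroes. By \cite[Proposition 5.7]{IK}, there are $O(\log Q\log(|t|+3))$ of these with $|\Im\rho-t|\le1$. The zeroes with $|\Im\rho|\le T$ therefore contribute $O(x^{1-\delta}\log Q)$, and the others contribute $O(xT^{-1}\log Q)$.
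\end{proof}

In case (a), Lemma~\ref{qrh} allows $\delta=\theta$ and $T=x$. The terms with $m$ not prime contribute $O([E:\Q]x^{1/2})$. Thus, for a character $\psi$ as in (a),
\begin{equation}\label{hecke}
\sum_{\deg\pp=1}\psi(\pp)w(\Nm\pp/x)\log\Nm\pp=rW(1)x+O(x^{1-\theta}\log Q).
\end{equation}
In particular, for a non-principal Dirichlet character $\chi$ of modulus at most $N^4$,
\begin{equation}\label{dirichlet}
\M(1)=1+O(x^{-\theta}\LL),\qquad\M(\chi)\ll x^{-\theta}\LL.
\end{equation}

The next lemma is a smoothed Chebotarev theorem, obtained by the usual reduction to cyclic subgroups \cite{LO}. See \cite{FSW} for an unsmoothed version.

\begin{lemma}[The Chebotarev estimate]\label{cheb}
Let $\ell$ be a prime, and let $\Omega/\Q$ be a finite Galois extension with group $G$, unramified at the primes not dividing $N\ell$. If $\mathcal C\subseteq G$ is stable under conjugation, then
\[
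\M\big(\{p\ne\ell:\mathrm{Frob}_p\in\mathcal C\}\big)=\frac{|\mathcal C|}{|G|}+O\big(x^{-\theta}|G|\log(N\ell|G|)\big).
\]
\end{lemma}

\begin{proof}
Let $\gamma\in G$ have centraliser $Z$, and put $H=\langle\gamma\rangle$ and $E=\Omega^H$. The indicator function of the class of $\gamma$ is
\[
\frac1{|Z|}\sum_{\psi\in\widehat H}\overline{\psi(\gamma)}\,\mathrm{Ind}_H^G\psi.
\]
Regard each $\psi$ as a primitive Hecke character of $E$. For $p\nmid N\ell$, the value of $\mathrm{Ind}_H^G\psi$ at $\mathrm{Frob}_p$ is $\sum_{\Nm\pp=p}\psi(\pp)$. By the conductor-discriminant formula, the product of the quantities $Q$ attached to these characters is $3^{|G|}d_\Omega$. Also $\log d_\Omega\le|G|\log(N\ell|G|)$ by \cite[\S1.4]{Serre}.

Apply \eqref{hecke} to each $\psi$. Discarding the primes above $N\ell$ costs $O([E:\Q]\log N\ell)$ each time. The class of $\gamma$ therefore has mean
\[
\frac1{|Z|}\Big(1+O\big(x^{-\theta}|G|\log(N\ell|G|)\big)\Big).
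\]
The sum of $1/|Z|$ over the classes in $\mathcal C$ is $|\mathcal C|/|G|\le1$, and the lemma follows.
\end{proof}

\section{The auxiliary prime}\label{aux}

We need a small prime of $F$ above which $f$ and $g$ remain distinct. Its size must be bounded in terms of $D$, although $n_K=[K:\Q]$ may be much larger. We use Sturm's bound in the following weak form: an element of $S_k(\Gamma_1(M))$ is zero if its coefficients vanish for all $n\le kM^2$.

\begin{lemma}[The discriminant]\label{disc}
We have $\log d_K\ll n_Kk\LL$ and $\log d_F\ll Dk\LL$.
\end{lemma}

\begin{proof}
Put $R=kN^2$, and let $K_f$ be the coefficient field of $f$. We claim that the $a_n$ with $n\le R$ span $K_f$ over $\Q$. Otherwise there is a non-zero $c\in K_f$ with $\mathrm{Tr}_{K_f/\Q}(ca_n)=0$ for all $n\le R$. Sturm's bound then gives $\sum_\sigma c^\sigma f^\sigma=0$, where $\sigma$ runs over the embeddings of $K_f$. This is impossible, since distinct newforms are linearly independent.

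The same applies to $g$, so the products $a_mb_n$ with $m,n\le R$ span $K$. Hence $n_K\le R^2$, and by \eqref{deligne} the field $K$ has a basis of algebraic integers whose conjugates all have modulus at most $4R^k$. Hadamard's inequality gives $d_K\le(16n_KR^{2k})^{n_K}$, which is the first assertion. The second follows because $d_F^{[K:F]}$ divides $d_K$.
\end{proof}

\begin{lemma}[Reduction without congruence]\label{prime}
There are an odd prime $\ell\nmid N$, with $\ell\le(Dk\LL)^{O(1)}$, and a ring homomorphism $\iota:\mathcal O_K\to\overline\F_\ell$ such that $\iota(\mathcal O_F)=\F_\ell$ and $\iota(a_m)\ne\iota(b_m)$ for some $m$ coprime to $N\ell$.
\end{lemma}

\begin{proof}
The series $\sum_{(n,N)=1}(a_n-b_n)q^n$ lies in $S_k(\Gamma_1(N^3))$, and it is non-zero by strong multiplicity one; see \cite[\S4.6]{Miyake} for both facts. So $\alpha=a_m-b_m\ne0$ for some $m\le kN^6$ coprime to $N$. By \eqref{deligne}, $\log|\Nm_{K/\Q}\alpha|\ll n_Kk\LL$.

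Call a prime $\mathfrak l$ of $F$ \emph{bad} if every prime of $K$ above it divides $\alpha$. A prime of $K$ with ramification index $e$ over $F$ divides the different $\mathfrak D_{K/F}$ at least $e-1$ times. Therefore the product of the ideals $\mathfrak l\mathcal O_K$, over all bad $\mathfrak l$, divides $\alpha\mathfrak D_{K/F}$. Taking norms and using Lemma~\ref{disc}, we obtain
\[
\sum_{\mathfrak l\text{ bad}}\log\Nm\mathfrak l\le\frac{\log|\Nm_{K/\Q}\alpha|+\log d_K}{[K:F]}\ll Dk\LL.
\]
The corresponding sum over $\mathfrak l\mid2Nm$ is $O(D\LL)$. On the other hand, \eqref{hecke} for the trivial character of $F$ gives
\[
\sum_{\deg\mathfrak l=1}w(\Nm\mathfrak l/y)\log\Nm\mathfrak l=W(1)y+O(y^{1-\theta}Dk\LL).
\]
Take $y$ to be a large fixed power of $Dk\LL$. Then some prime $\mathfrak l$ of degree one and norm $\ell\le y$ is not bad and does not divide $2Nm$. Let $\iota$ be reduction modulo a prime above $\mathfrak l$ that does not divide $\alpha$.
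\end{proof}

\section{Proof of Lemma \ref{small}}\label{pf1}

We begin with a known uncertainty principle for finite groups; compare \cite{GGI}.

\begin{lemma}\label{support}
Let $\phi$ be a non-zero function from a finite group $\Gamma$ to a field. If the left translates of $\phi$ span a space of dimension at most $d$, then $\phi$ is non-zero on at least $|\Gamma|/d$ elements.
\end{lemma}

\begin{proof}
Choose a basis of the space consisting of translates. At each point of $\Gamma$ some translate is non-zero, and hence so is some member of the basis. Thus at most $d$ translates of the support of $\phi$ cover $\Gamma$.
\end{proof}

Take $\ell$ and $\iota$ from Lemma~\ref{prime}. By Deligne's theorem \cite[Th\'eor\`eme 6.7]{DS} there is a semisimple representation $\rho_f:\mathrm{Gal}(\overline\Q/\Q)\to\GL_2(\overline\F_\ell)$ with finite image, unramified outside $N\ell$, such that
\[
\tr\rho_f(\mathrm{Frob}_p)=\iota(a_p),\qquad\det\rho_f(\mathrm{Frob}_p)=\iota(\chi_f(p))p^{k-1}\qquad(p\nmid N\ell).
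\]
Define $\rho_g$ in the same way. Let $H_f$ be the group of all matrices of determinant one that are scalar multiples of elements of the image of $\rho_f$, and define $H_g$ likewise.

\begin{lemma}[The size of the image]\label{image}
Each of $H_f$ and $H_g$ has at most $(2\ell)^4$ elements.
\end{lemma}

\begin{proof}
We use Burnside's trace argument. Every element $A$ of the image of $\rho_f$ is a Frobenius element at some $p\nmid N\ell$. By \eqref{conj},
\[
(\tr A)^2/\det A=\iota(|a_p|^2)/p^{k-1}\in\F_\ell.
\]
Hence the trace takes at most $2\ell$ values on $H_f$.

Since $\rho_f$ is semisimple, the $\overline\F_\ell$-algebra spanned by $H_f$ consists, up to conjugation, of all matrices, of the diagonal matrices, or of the scalars. In each case the form $\tr(XY)$ is non-degenerate, because $\ell$ is odd. Choose a basis $Y_1,\dots,Y_d\in H_f$ of this algebra, where $d\le4$. An element $X\in H_f$ is determined by the $d$ values $\tr(XY_i)$, and each has at most $2\ell$ possibilities. The same argument applies to $H_g$.
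\end{proof}

Put $\omega=\chi_f\overline{\chi_g}$. We distinguish two cases.

Suppose first that $\omega$ has order at most $7$. Let $\Gamma$ be the image of $(\rho_f,\rho_g)$, and put $\phi(A,B)=\tr A-\tr B$ for $(A,B)\in\Gamma$. If $\phi$ vanished identically, the identity $2\det A=(\tr A)^2-\tr(A^2)$ would give $\det\rho_f=\det\rho_g$. The Hecke relations would then give $\iota(a_m)=\iota(b_m)$ for all $m$ coprime to $N\ell$, contrary to Lemma~\ref{prime}. The translates of $\phi$ are linear combinations of the eight entries of $A$ and $B$. So, by Lemma~\ref{support}, $\phi$ is non-zero on at least one eighth of $\Gamma$.

Let $G$ be the quotient of $\Gamma$ by its subgroup of pairs $(zI,zI)$. Each element of $\Gamma$ is a scalar multiple of a pair $(A_1,zB_1)$, where $A_1\in H_f$, $B_1\in H_g$, and $z^2$ is a value of $\iota\circ\overline\omega$. Hence $|G|\le14(2\ell)^8$. The condition $\phi\ne0$ defines a conjugation-stable subset of $G$ of density at least $1/8$, and every prime $p\nmid N\ell$ with Frobenius in this subset belongs to $\PP$. Lemma~\ref{cheb} gives
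\begin{equation}\label{alg}
\M(\PP)\ge\frac18-O\big(x^{-\theta}\ell^8(\LL+\log\ell)\big).
\end{equation}

Suppose next that $\omega$ has order at least $8$. The trace is non-zero at the identity, so by Lemma~\ref{support} it is non-zero on at least a quarter of the image of $\rho_f$. This condition descends to the projective image, which has at most $(2\ell)^4$ elements. Lemma~\ref{cheb} gives
\[
\M(\{p:a_p\ne0\})\ge\frac14-O\big(x^{-\theta}\ell^4(\LL+\log\ell)\big).
\]
If $a_p=b_p\ne0$, then $\omega(p)=1$ by \eqref{conj}. The characters $\omega^j$ with $1\le|j|\le7$ are non-principal, so \eqref{dirichlet} yields
\[
\M(\{p:\omega(p)=1\})\le\M\bigg(\Big|\frac18\sum_{j=0}^7\omega^j\Big|^2\bigg)=\frac18+O(x^{-\theta}\LL).
\]
Subtracting, we obtain \eqref{alg} in this case too.

Since $\ell\le(Dk\LL)^{O(1)}$, the error in \eqref{alg} is at most $\varepsilon/2$ when $x\ge(Dk\LL)^{C_1}$ and $C_1$ is large. This gives \eqref{target} and proves Lemma~\ref{small}.

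\section{Proof of Lemma \ref{large}}\label{pf2}

We recall the facts we need about complex multiplication (CM) from \cite[\S\S3--4]{Ribet}. A newform of weight $k\ge2$ that is fixed by a non-trivial twist is fixed by exactly one such twist, namely that by the character $\eta_E$ of an imaginary quadratic field $E\subset\mathbb C$. The form then comes from a Hecke character $\psi$ of $E$, of conductor $\mathfrak m$, with $\psi((\alpha))=\alpha^{k-1}$ for $\alpha\equiv1\pmod{\mathfrak m}$. Its level is $d_E\Nm\mathfrak m$, and its coefficient at a split prime $p=\pp\overline\pp$ not dividing the level is $\psi(\pp)+\psi(\overline\pp)$.

\begin{lemma}[A common CM field]\label{cm}
If $f$ and $g$ have CM by the same field $E$, then $\M(\PP)\ge1/4-O(x^{-\theta}\LL)$.
\end{lemma}

\begin{proof}
Let $\psi_f$ and $\psi_g$ be the two Hecke characters. Their quotient $\xi=\psi_f/\psi_g$ is non-trivial, has finite order, and has conductor dividing $N\mathcal O_E$. Let $p=\pp\overline\pp\ge5$ be a split prime with $p\nmid N$ and $a_p=b_p$. Then
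\[
\psi_g(\pp)(\xi(\pp)-1)=-\psi_g(\overline\pp)(\xi(\overline\pp)-1).
\]
Suitable powers of $\psi_g(\pp)$ and $\psi_g(\overline\pp)$ lie in $\mathcal O_E$ and generate powers of $\pp$ and $\overline\pp$ respectively. These two numbers are therefore coprime algebraic integers, and their conjugates all have modulus $p^{(k-1)/2}>2$. It follows that $(\xi(\pp)-1)/\psi_g(\overline\pp)$ is an algebraic integer whose conjugates all have modulus less than one. Hence $\xi(\pp)=1$, and then $\xi(\overline\pp)=1$.

So, among the primes $p\ge5$ not dividing $N$, the function $h(p)=\sum_{\Nm\pp=p}(1-\Re\xi(\pp))$ is supported on $\PP$. It is at most $4$, and \eqref{hecke} gives $\M(h)=1+O(x^{-\theta}\LL)$.
\end{proof}

This proves Lemma~\ref{large} for such pairs. From now on we assume that $f$ and $g$ do not have CM by the same field. The same is then true of each pair $(f^\sigma,g^\sigma)$.

Interchanging $f$ and $g$ if necessary, we may assume that $F_g=\Q(|b_p|^2:p\nmid N)$ has degree at least $D^{1/2}$. Choose a set $\mathcal S$ of at least $D^{1/2}$ embeddings $K\to\mathbb C$ with distinct restrictions to $F_g$. For $\sigma\in\mathcal S$ and $p\nmid N$, put
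\[
u_\sigma(p)=\frac{|b_p^\sigma|^2}{p^{k-1}}-1,\qquad v_\sigma(p)=\frac{a_p^\sigma\overline{b_p^\sigma}}{p^{k-1}}.
\]
By \eqref{conj} we have $|b_p^\sigma|^2=\sigma(|b_p|^2)$. Hence the function $u_\sigma$ determines $\sigma\in\mathcal S$.

\begin{lemma}[The two families]\label{families}
For $\sigma\in\mathcal S$ there are cuspidal representations $U_\sigma$ and $V_\sigma$ with the following properties.
\begin{enumerate}
\item[(i)] Their analytic conductors are at most $(kN)^{O(1)}$. At each $p\nmid N$ they are unramified, with Satake parameters of modulus one.
\item[(ii)] On the primes $p\nmid N$, each of $u_\sigma-\lambda_{U_\sigma}$ and $v_\sigma-\lambda_{V_\sigma}$ is either zero or a non-principal Dirichlet character of modulus at most $N^4$.
\item[(iii)] Each of the maps $\sigma\mapsto U_\sigma$ and $\sigma\mapsto V_\sigma$ is at most $16$-to-one.
\end{enumerate}
\end{lemma}

\begin{proof}
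Let $\pi$ and $\pi'$ be the unitary cuspidal representations attached to $f^\sigma$ and $g^\sigma$. By Gelbart and Jacquet \cite{GJ} and Ramakrishnan \cite[Theorem M]{Ram00}, there are isobaric automorphic representations
\[
\pi'\boxtimes\widetilde{\pi'}=1\boxplus\Ad\pi'\qquad\text{and}\qquad\pi\boxtimes\widetilde{\pi'}
\]
of $\GL_4(\mathbb A_\Q)$ with the corresponding Rankin--Selberg local factors. Their traces at $p\nmid N$ are $1+u_\sigma(p)$ and $v_\sigma(p)$. Their conductors are at most $N^4$ by \cite{BH}, and their archimedean parameters are $O(k)$. The representations and characters chosen below are constituents of these two. This gives the bound on the moduli in (ii) and, with \eqref{deligne}, gives (i).

If $g$ has no CM, then $\Ad\pi'$ is cuspidal, and we take $U_\sigma=\Ad\pi'$. If $g$ has CM by $E$, then $\pi'$ is induced from a unitary Hecke character $\mu$ of $E$. Writing $\mu^c$ for its conjugate under $\mathrm{Gal}(E/\Q)$, we have $\Ad\pi'=\eta_E\boxplus U_\sigma$, where $U_\sigma$ is induced from $\mu/\mu^c$. This character has infinite order because $k\ge2$, so $U_\sigma$ is cuspidal. The field $E$ does not depend on $\sigma$. In both cases, therefore, $U_\sigma$ determines $u_\sigma$ and hence $\sigma$.

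We shall also use the fact that any twist of $\Ad\pi'$ by a character unramified outside $N$ determines $\sigma$. Indeed, if $S_p$ is the Satake matrix of the twist, then
\begin{equation}\label{cube}
(\tr S_p)^3/\det S_p=u_\sigma(p)^3,
\end{equation}
and $u_\sigma(p)$ is real.

Suppose that $f$ is a twist of $g$. Then neither form has CM, since they would share a CM field. We have $\pi=\pi'\otimes\xi$ for a non-principal Dirichlet character $\xi$, and
\[
\pi\boxtimes\widetilde{\pi'}=\xi\boxplus(\Ad\pi'\otimes\xi).
\]
Take $V_\sigma=\Ad\pi'\otimes\xi$. It is cuspidal, and it determines $\sigma$ by \eqref{cube}.

Suppose finally that $f$ is not a twist of $g$, so that $\pi$ is not a twist of $\pi'$. Take $V_\sigma=\pi\boxtimes\widetilde{\pi'}$. If neither form has CM, this is cuspidal by \cite[Theorem M]{Ram00}. Otherwise one factor is induced from a character $\mu$ of a field $E$. Call the other factor $\tau$. The same theorem says that $V_\sigma$ is cuspidal provided that the base change $\tau_E$ is cuspidal and is not isomorphic to $\tau_E\otimes\mu^c/\mu$. The first condition holds because $\tau$ does not have CM by $E$. The second follows on comparing central characters, since $\mu^c/\mu$ has infinite order.

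It remains to check (iii) in this last case. Let $\omega_\sigma$ be the quotient of the central characters of $\pi$ and $\pi'$. The exterior square of the Satake matrix of $V_\sigma$ at $p\nmid N$ is the Satake matrix of
\[
(\Ad\pi\otimes\omega_\sigma)\boxplus(\Ad\pi'\otimes\omega_\sigma).
\]
By Jacquet and Shalika \cite{JS}, these matrices determine the constituents of this isobaric sum, of which there are at most four. Given $V_\sigma$, there are thus at most $2^4$ possibilities for $\Ad\pi'\otimes\omega_\sigma$. Each determines $\sigma$ by \eqref{cube}.
\end{proof}

We can now choose a good conjugate. Let $J\ge2$ be a constant, to be fixed in terms of $\varepsilon$, and put
\[
T=\LL^J,\qquad\delta=\frac{J\log\LL}{\log x},
\]
so that $x^\delta=T$. If $C_2\ge J/\theta$, then $\delta\le\theta$. By Lemmas~\ref{density} and~\ref{families}, the number of $\sigma\in\mathcal S$ for which $L(s,U_\sigma)L(s,V_\sigma)$ has a zero in \eqref{box} is at most
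\[
\exp\bigg(c_J\Big(1+\frac{\LL\log\LL}{\log x}\Big)\bigg),
\]
where $c_J$ depends only on $J$. If $C_2>2c_J$, this is less than $D^{1/2}\le|\mathcal S|$. We may therefore fix a $\sigma\in\mathcal S$ for which there is no such zero.

Apply Lemma~\ref{explicit} to $L(s,\Pi)$, where $\Pi$ is $U_\sigma$ or $V_\sigma$. We have $|\Lambda_L(p^j)|\le4\log p$ for $p\nmid N$. For $p\mid N$, the general bound $p^{1/2}$ for the local parameters of a unitary cuspidal representation gives $|\Lambda_L(p^j)|\le4p^{j/2}\log p$. The higher prime powers and the primes dividing $N$ thus contribute $O(x^{1/2}\LL)$, and so $\M(\lambda_\Pi)\ll\LL^{1-J}$. By \eqref{dirichlet} and Lemma~\ref{families}(ii),
\[
\M(1+u_\sigma-v_\sigma)=1+O(\LL^{1-J}),
\]
with an implied constant independent of $J$. However,
\[
1+u_\sigma(p)-v_\sigma(p)=\frac{\overline{b_p^\sigma}\,(b_p^\sigma-a_p^\sigma)}{p^{k-1}}.
\]
This vanishes for $p\notin\PP$, and by \eqref{deligne} its modulus is at most $8$. Hence
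\[
8\,\M(\PP)\ge1-O(\LL^{1-J}).
\]
Choosing first $J$ and then $C_2$ large enough, we obtain \eqref{target}. This proves Lemma~\ref{large}, and with it Theorems~\ref{thm1} and~\ref{thm2}.

\begin{thebibliography}{99}

\bibitem{Brumley} F.~Brumley, Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions, \emph{Amer. J. Math.} 128 (2006), 1455--1474.

\bibitem{BH} C.~J. Bushnell and G.~Henniart, An upper bound on conductors for pairs, \emph{J. Number Theory} 65 (1997), 183--196.

\bibitem{CG} S.~Chow and A.~Ghitza, Distinguishing newforms, arXiv:1404.4508.

\bibitem{CT} D.~Cureton and J.~Thorner, A quasi-Riemann hypothesis for Dedekind zeta functions, preprint (2026), hexagon:2610.00200v2.

\bibitem{Deligne} P.~Deligne, La conjecture de Weil. I, \emph{Publ. Math. IH\'ES} 43 (1974), 273--307.

\bibitem{DS} P.~Deligne and J.-P. Serre, Formes modulaires de poids 1, \emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 507--530.

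\bibitem{DK} W.~Duke and E.~Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, \emph{Invent. Math.} 139 (2000), 1--39.

\bibitem{FSW} C.~Frei, E.~Sofos and M.~Widmer, Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields, preprint (2026), arXiv:2610.18491.

\bibitem{GJ} S.~Gelbart and H.~Jacquet, A relation between automorphic representations of $\GL(2)$ and $\GL(3)$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978), 471--542.

\bibitem{GH} D.~Goldfeld and J.~Hoffstein, On the number of Fourier coefficients that determine a modular form, \emph{Contemp. Math.} 143 (1993), 385--393.

\bibitem{GGI} D.~Goldstein, R.~M. Guralnick and I.~M. Isaacs, Inequalities for finite group permutation modules, \emph{Trans. Amer. Math. Soc.} 357 (2005), 4017--4042.

\bibitem{HY} P.~Humphries and L.~Yang, Rankin--Selberg subconvexity via spectral reciprocity, preprint (2026), arXiv:2606.11451.

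\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{JS} H.~Jacquet and J.~A. Shalika, On Euler products and the classification of automorphic forms. II, \emph{Amer. J. Math.} 103 (1981), 777--815.

\bibitem{KMV} E.~Kowalski, P.~Michel and J.~VanderKam, Rankin--Selberg $L$-functions in the level aspect, \emph{Duke Math. J.} 114 (2002), 123--191.

\bibitem{LO} J.~C. Lagarias and A.~M. Odlyzko, Effective versions of the Chebotarev density theorem, in \emph{Algebraic Number Fields}, Academic Press, 1977, 409--464.

\bibitem{Liu} B.~Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, preprint (2026), arXiv:2610.26835.

\bibitem{Miyake} T.~Miyake, \emph{Modular Forms}, Springer, 1989.

\bibitem{OpenAI} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 30 September 2026.

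\bibitem{Raju} C.~Raju, Sub-convexity problem for Rankin--Selberg $L$-functions, arXiv:1807.11092.

\bibitem{Ram94} D.~Ramakrishnan, A refinement of the strong multiplicity one theorem for $\GL(2)$, \emph{Invent. Math.} 116 (1994), 645--649.

\bibitem{Ram00} D.~Ramakrishnan, Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$, \emph{Ann. of Math.} 152 (2000), 45--111.

\bibitem{Ribet} K.~A. Ribet, Galois representations attached to eigenforms with Nebentypus, in \emph{Modular Functions of One Variable V}, Lecture Notes in Math. 601, Springer, 1977, 17--51.

\bibitem{Rohrlich} D.~E. Rohrlich, On $L$-functions of elliptic curves and cyclotomic towers, \emph{Invent. Math.} 75 (1984), 409--423.

\bibitem{Serre} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981), 123--201.

\bibitem{Sturm} J.~Sturm, On the congruence of modular forms, in \emph{Number Theory (New York, 1984--1985)}, Lecture Notes in Math. 1240, Springer, 1987, 275--280.

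\bibitem{TZ} J.~Thorner and A.~Zaman, An unconditional $\GL_n$ large sieve, \emph{Adv. Math.} 378 (2021), 107529.

\end{thebibliography}
\end{document}
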